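\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1:} (\emph{#2})}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\renewcommand{\S}{{\mathbb S}}
\renewcommand{\H}{{\mathbb H}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\q}{{\mathfrak q}}
\newcommand{\bL}{{\underline L}}
\newcommand{\spartial}{{\slash\!\!\!\partial}}
\newcommand{\Pn}{\Phi^{(n)}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Soliton resolution for wave maps]
{Null Energy and Soliton Resolution for Wave Maps in dimension $2+1$}
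\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a wave map from $\R^{2+1}$ into a compact manifold cannot
concentrate energy along the light cone of a singularity. For homogeneous
targets, and in particular for spheres, we deduce soliton resolution at most
times, both at blowup and at infinite time, with no symmetry or size
assumption. For maps into $\S^2$ with energy below $4\pi(|\deg|+2)$ the
resolution holds at all times.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns the asymptotic shape of large wave maps from $\R^{2+1}$
into a compact connected Riemannian manifold $\M$. Sterbenz and Tataru
\cite[Theorems 1.3 and 1.5]{ST2} proved that near a singularity, or as
$t\to\infty$, either a Lorentz transformed harmonic map bubbles off or the
solution is energy dispersed. In the second case it is controlled by
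\cite{ST1}. Their theorem produces one soliton and says nothing about the
remaining energy. Our aim is to account for that energy.

Embed $\M$ isometrically in $\R^N$, with second fundamental form
$\mathcal S$. The equation is
\[
 \Box\Phi=-\mathcal S(\Phi)(\partial^\alpha\Phi,\partial_\alpha\Phi).
\]
We write $\partial=(\partial_t,\nabla)$ and $\hat x=x/|x|$. The energy
density, the momentum density and the conserved energy are
\[
 e=\tfrac12|\partial\Phi|^2,\qquad p=-\partial_t\Phi\cdot\nabla\Phi,\qquad
 \E[\Phi]=\int_{\R^2}e\,dx .
\]
A solution is \emph{classical} if its data are smooth and trivial outside a
compact set. An unmarked norm is that of $L^2(\R^2)$, and $\Phi_k=P_k\Phi$
denotes a spatial Littlewood--Paley piece.

We use the small data theory in the following form.

\begin{thm}[\cite{Tao}, \cite{Tat}]\label{small}
For each $0<\eta\le\frac1{10}$ there is $\epsilon(\eta)>0$ such that classical
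data at $t=1$ with energy at most $\epsilon(\eta)$ have a global smooth
solution $\Phi$ with the following properties. There is a sequence $c_k$ with
\[
 \|\partial\Phi_k\|_{L^\infty L^2}\le c_k,\qquad
 \sum_k c_k^2\lesssim_{\M}\E[\Phi].
\]
For each $k\in\Z$ and $T>1$ there is an $N\times N$ matrix field $U$ on
$[1,T]\times\R^2$ with
\[
 \|U^tU-I\|_{L^\infty}+2^{-k}\|\partial U\|_{L^\infty}\le\eta,\qquad
 \|\partial(U\Phi_k-w)\|_{L^\infty L^2}\le\eta c_k,
\]
where $w$ is the free wave with the same data as $U\Phi_k$ at $t=1$.
\end{thm}

The second part is the renormalization step in the proofs of Tao \cite{Tao},
for spheres, and Tataru \cite{Tat}, for general $\M$; see also
\cite[Proposition 3.1]{ST1} for the construction of $U$. The gauge $U$ removes
the antisymmetric low-high term in the equation for $\Phi_k$. The remaining
terms in $\Box(U\Phi_k)$ are of size $\eta c_k$ in a space which the Duhamel
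operator maps into the energy space.

Our notation for cones is that of \cite{ST2}. With $u=t-|x|$ we put
\[
 C=\{u\ge0\},\qquad C_I=C\cap\{t\in I\},\qquad S_t=\{x:|x|\le t\},
\]
and $L=\partial_t+\partial_r$, $\bL=\partial_t-\partial_r$,
$\spartial=r^{-1}\partial_\theta$. The energy $\E_{S_t}$ on $S_t$ is
nondecreasing, and its increment is the flux
\[
 \F_{[t_0,t_1]}=\E_{S_{t_1}}-\E_{S_{t_0}}
 =\frac12\int_{t_0}^{t_1}\!\!\int_{|x|=t}
 \big(|L\Phi|^2+|\spartial\Phi|^2\big)\,ds\,dt .
\]

For $|v|<1$ let $A_v$ be the linear map which stretches the direction of $v$
by $(1-|v|^2)^{-1/2}$. A \emph{soliton} of velocity $v$ is a wave map
\[
 Q(t,x)=\omega(A_v(x-vt)),
\]
where $\omega:\R^2\to\M$ is a nonconstant harmonic map of finite energy. Its
\emph{rest mass} is $\E[\omega]$. Since $\omega$ is conformal,
$\E[Q]=(1-|v|^2)^{-1/2}\E[\omega]$.

Given discs $D_t\subset S_t$, we say that $\Phi$ \emph{resolves in $D_t$ along
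$t_n$} if there are finitely many solitons $Q_l$ (possibly none) with
velocities $v_l$, points $x_{l,n}$ and scales $r_{l,n}$ such that
\begin{equation}\label{res}
 \Big\|\partial\Phi(t_n)-\sum_l\frac1{r_{l,n}}(\partial Q_l)
 \Big(0,\frac{\cdot-x_{l,n}}{r_{l,n}}\Big)\Big\|_{L^2(D_{t_n})}\to0,
 \qquad \frac{x_{l,n}}{t_n}\to v_l,\qquad \frac{r_{l,n}}{t_n}\to0,
\end{equation}
and
\begin{equation}\label{orth}
 \frac{r_{l,n}}{r_{l',n}}+\frac{r_{l',n}}{r_{l,n}}
 +\frac{|x_{l,n}-x_{l',n}|}{r_{l,n}}\to\infty\qquad(l\ne l').
\end{equation}
The target is \emph{homogeneous} if its isometry group acts transitively. When
$\M=\S^2$ we write $\q=\Phi\cdot(\partial_1\Phi\times\partial_2\Phi)$, so that
$|\q|\le e$ and $\int\q\,dx=4\pi\deg\Phi$ for classical maps.

\subsection{The Blowup Problem}

After reversing time we place the singularity at the tip of $C$.

\begin{thm}\label{blow}
Let $\Phi:C_{(0,1]}\to\M$ be a smooth wave map.
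\begin{enumerate}[A)]
\item For every compact $\M$, no energy concentrates along the cone:
\[
 \lim_{\sigma\to0}\ \limsup_{t\to0}\int_{(1-\sigma)t\le|x|\le t}e\,dx=0 .
\]
\item If $\M$ is homogeneous, then $\Phi$ resolves in $S_t$ along a sequence
$t_n\to0$. More precisely, let $s_n\to0$ and $\eta>0$ be arbitrary. On a
subsequence there are sets $\T_n\subset[s_n,2s_n]$ with
$|\T_n|\ge(1-\eta)s_n$ such that $\Phi$ resolves along a subsequence of every
sequence $t_n\in\T_n$. All these decompositions have the same total rest mass.
\item If $\M=\S^2$ and
$\limsup_{t\to0}\big(\E_{S_t}-|\int_{S_t}\q\,dx|\big)<8\pi$, then $\Phi$
resolves in $S_t$ along a subsequence of every sequence $t_n\to0$.
\end{enumerate}
\end{thm}

Two earlier results are closest to this one. Grinis \cite{Gr} showed, for
spheres and along a sequence of times, that the energy strictly inside the
cone is carried by solitons. His remainder may still carry energy along the
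cone. Duyckaerts, Jia, Kenig and Merle \cite{DJKM2} excluded such energy for
maps into $\S^2$ with energy below $4\pi+\epsilon$, where $\epsilon$ is small,
and obtained resolution at all times in that range. They stated the general
case of A) as an open question. Part C) includes every singularity which
concentrates energy less than $8\pi$.

Under equivariant symmetry, resolution along a sequence is due to C\^ote
\cite{Co} and Jia--Kenig \cite{JK}, and resolution at all times to
Duyckaerts--Kenig--Martel--Merle \cite{DKMM} and Jendrej--Lawrie \cite{JL}.
For the nonradial focusing wave equation, resolution along a sequence is
proved in \cite{DJKM1}. The idea of eliminating null energy by a channel of
energy for outgoing waves comes from that paper. In three dimensions,
Chen--Holmer--Shen \cite{CHS} recently obtained resolution along a subsequence
of any prescribed sequence of times for bounded global solutions of that
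equation.

\subsection{The Long Time Problem}

A global solution may carry radiation at bounded distance from the cone. The
analogue of A) says that there is no other null energy. Fix any function
$R(t)\to\infty$ with $R(t)=o(t)$, and let $D_t=\{|x|\le t-R(t)\}$.

\begin{thm}\label{glob}
Let $\Phi:C_{[1,\infty)}\to\M$ be a smooth wave map with
$\sup_t\E_{S_t}<\infty$.
\begin{enumerate}[A)]
\item For every compact $\M$,
\[
 \lim_{\sigma\to0,\ R\to\infty}\ \limsup_{t\to\infty}
 \int_{(1-\sigma)t\le|x|\le t-R}e\,dx=0 .
\]
\item Parts B) and C) of Theorem~\ref{blow} hold as $t\to\infty$, with
resolution in $D_t$.
\item Let $\M$ be any compact manifold. Suppose that $\Phi$ is constant in
$\{u\le c\}$ for some $c>0$, and extend it by this constant. Then there is a
finite energy free wave $w$ such that
$\|\partial w(t)-1_{\R^2\setminus D_t}\partial\Phi(t)\|\to0$.
\end{enumerate}
\end{thm}

For the Cauchy problem the two theorems give the following.

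\begin{cor}[Soliton resolution]\label{cor}
Let $\M$ be homogeneous, and let $\Phi$ be a classical wave map with maximal
forward time $T_+$. Then along a sequence $t_n\to T_+$,
\[
 \partial\Phi(t_n)=V(t_n)+\sum_l\frac1{r_{l,n}}(\partial Q_l)
 \Big(0,\frac{\cdot-x_{l,n}}{r_{l,n}}\Big)+o_{L^2(\R^2)}(1),
\]
with finitely many solitons $Q_l$ whose parameters obey \eqref{orth}. Here
$V\in L^2$ is independent of time if $T_+<\infty$, and $V=\partial w$ for a
free wave $w$ if $T_+=\infty$.

If $\M=\S^2$ and $\E[\Phi]<4\pi(|\deg\Phi|+2)$, then this holds along a
subsequence of every sequence $t_n\to T_+$.
\end{cor}

The last condition leaves too little energy for a bubble of the opposite
orientation. In degree zero it is the threshold of Lawrie--Oh \cite{LO}.

These results fall short of the full soliton resolution conjecture. Apart from
the case of $\S^2$ just described, we do not exclude a set of times of density
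zero at which bubbles collide. We do not prove the decomposition for
inhomogeneous targets. Finally, the solitons and their velocities may depend
on the subsequence.

\section{Overview of the Proof}

The two theorems are proved together. We write $t_*=0$ or $t_*=\infty$ for the
limiting time, and $E=\lim_{t\to t_*}\E_{S_t}$. Note that $\F_{[t_0,t_1]}\to0$
as $t_0,t_1\to t_*$.

\step{1}{Self-similar limits} As in \cite{ST2}, a weighted energy estimate
produces many times at which $\Phi$ is almost self-similar. In the limit, the
energy lies on finitely many time-like rays and on the generators of the cone.

\step{2}{Small outgoing waves} A small wave map which starts out on a circle
and moves outward stays near the light cone. For $\S^2$ this is the channel of
energy inequality of \cite{DJKM2}. We give a proof for any target.

\step{3}{Large null energy} This is the main new point. The null energy which
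travels in a narrow range of directions has in its causal past only a narrow
cap of the initial disc, together with the exterior of the cone. A Lorentz
boost in those directions makes the energy of the cap small, however large it
was. Thus Step 2 applies in each of finitely many frames, and the losses can
be added up. The large data theorem of \cite{ST1} is not needed.

\step{4}{Time-like energy} For homogeneous targets, the conservation laws put
$\partial\Phi$ in $W^{1,1}$ up to a small error. This excludes energy between
the bubbles. The method is that of Lin--Rivi\`ere \cite{LR}, which Grinis
\cite{Gr} brought to wave maps into spheres.

\step{5}{From some times to most times} The total rest mass is almost
monotone, and its limit points lie in a countable set. Hence it converges, and
every sequence of times is self-similar. For $\S^2$, Bogomolny's identity then
controls every single time.

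\section{Weighted Energy Estimates}

The energy-momentum tensor
\[
 T_{\alpha\beta}=\partial_\alpha\Phi\cdot\partial_\beta\Phi
 -\tfrac12g_{\alpha\beta}\,\partial^\mu\Phi\cdot\partial_\mu\Phi
\]
is divergence free, with $T^{00}=e$, $T^{0j}=p_j$ and
\[
 T(L,\partial_t)=e-\hat x\cdot p
 =\tfrac12\big(|L\Phi|^2+|\spartial\Phi|^2\big)
 =\tfrac12|\nabla\Phi+\hat x\,\partial_t\Phi|^2 .
\]
It is nonnegative on pairs of future causal vectors. If $X,Y$ are such
vectors, then so is $2X^0\partial_t-X$. Hence
\begin{equation}\label{pos}
 0\le T(X,Y)\le2X^0\,T(\partial_t,Y).
\end{equation}

For $a\ge0$ let
\begin{gather*}
 \rho_a=\sqrt{(t+a)^2-|x|^2},\qquad
 X_a=\rho_a^{-1}\big((t+a)\partial_t+x\cdot\nabla\big),\\
 M_a(t)=\int_{S_t}T(\partial_t,X_a)\,dx
 =\int_{S_t}\frac{(t+a)e-x\cdot p}{\rho_a}\,dx .
\end{gather*}
The current $T_{\alpha\beta}X_a^\beta$ has divergence
$\rho_a^{-1}|X_a\Phi|^2$; see \cite[Section 3]{ST2}. Estimating the lateral
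boundary term by \eqref{pos}, we get for $a>0$
\begin{equation}\label{mono}
 M_a(t_1)+\iint_{C_{[t_0,t_1]}}\frac{|X_a\Phi|^2}{\rho_a}\,dx\,dt
 \le M_a(t_0)+2\Big(1+\frac{t_1}a\Big)^{\frac12}\F_{[t_0,t_1]} .
\end{equation}

We call a sequence of times $t_n\to t_*$ \emph{self-similar} if the maps
$\Pn(t,x)=\Phi(t_nt,t_nx)$ satisfy $X_0\Pn\to0$ in $L^2_{loc}$ of the open
cone. The next lemma is the pigeonhole argument of \cite{ST2}.

\begin{lem}\label{window}
If $a_n,b_n\to t_*$ and $b_n/a_n\to\infty$, then there are self-similar times
$t_n\in[a_n,b_n]$.
\end{lem}

\begin{proof}
Decrease $b_n$ so that $b_n/a_n\to\infty$ still holds and
$(b_n/a_n)^{1/2}\F_{[a_n,b_n]}\to0$. Since $M_{a_n}(a_n)\lesssim\E_{S_{a_n}}$,
the double integral in \eqref{mono}, with $a=t_0=a_n$ and $t_1=b_n$, is
bounded. Split $[a_n,b_n]$ into about $(\log(b_n/a_n))^{1/2}$ intervals of
equal logarithmic length. Let $t_n$ be the geometric midpoint of one whose
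contribution is smallest. After rescaling by $t_n$, these intervals exhaust
$(0,\infty)$ and their contributions tend to zero. Also
$X_{a_n/t_n}\to X_0$ locally uniformly in the open cone, and the energy is
bounded.
\end{proof}

\section{Self-Similar Limits}

A \emph{self-similar sequence} consists of smooth wave maps $\Pn$ in
$C_{[a_n,T_n]}$, where $a_n\to0$ and $T_n\to\infty$, such that the energies are
bounded, $\F_{[a_n,T_n]}[\Pn]\to0$, and $X_0\Pn\to0$ in $L^2_{loc}$ of the open
cone. Rescaling $\Phi$ at self-similar times gives such a sequence, for any
$a_n\to0$ and $T_n\to\infty$ with $a_nt_n,T_nt_n\to t_*$.

This notion is Lorentz invariant. Indeed, for a boost with Lorentz factor
$\gamma$ we have $t/(2\gamma)\le t'\le2\gamma t$ in $C$. By \eqref{pos} and the
energy identity, the energy and the flux grow at most by a factor $2\gamma$.

\begin{prop}\label{limit}
Every self-similar sequence has a subsequence with a \emph{limit measure}
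\[
 \lambda=\sum_jE_j\delta_{v_j}+\nu
\]
on the closed unit disc, in the following sense. The sum is finite,
$|v_j|<1$, and $\nu$ is a finite measure on the unit circle. With
$\ell_v=(1,v)$,
\begin{equation}\label{Tlim}
 1_C\,T^{\alpha\beta}[\Pn]\rightharpoonup
 dt\otimes\int\ell_v^\alpha\ell_v^\beta\,\delta_{x=tv}\,d\lambda(v)
 \qquad\text{in }\{t>0\}.
\end{equation}
For continuous $\varphi$, locally uniformly in $t>0$,
\begin{equation}\label{slice}
 \int_{S_t}\varphi(x/t)\,(e,p)[\Pn]\,dx\to\int\varphi(v)\,\ell_v\,d\lambda(v).
\end{equation}
\end{prop}

\begin{proof}
In the open cone write $t=\exp(\tau)\cosh y$ and $|x|=\exp(\tau)\sinh y$. Then
$\partial_\tau=\rho_0X_0$, and the level sets of $\tau$ are copies of $\H^2$.
The density $h=\frac12(|\partial_\tau\Phi|^2+|\nabla_{\H^2}\Phi|^2)$ of a wave
map obeys
\[
 \partial_\tau h=\dv_{\H^2}(\partial_\tau\Phi\cdot\nabla_{\H^2}\Phi)
 -|\partial_\tau\Phi|^2 .
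\]
For $\Pn$ the right side tends to zero in distributions. So on a subsequence
$h\,d\tau\,dA\rightharpoonup d\tau\otimes\mu$ for a measure $\mu$ on $\H^2$.
The energy crossing a hyperboloid is bounded, and has the nonnegative density
$h\cosh y-\sinh y\,\partial_\tau\Phi\cdot\partial_y\Phi$. Therefore $\mu$ is
finite.

We use \cite[Proposition 5.1]{ST2}: wave maps of small energy in a cube, with
$X\Pn\to0$ in $L^2$ for a time-like field $X$, are precompact in $H^1$ of the
middle third of the cube. Consider a point of the open cone lying over a point
of $\H^2$ whose $\mu$-mass is below a small constant $\epsilon_1$. After a
boost and a dilation it is the point $(1,0)$, near which $e\approx h$. By
averaging in time and finite speed of propagation, the energy is
$O(\epsilon_1)$ on all time slices of a small cube around it. Thus a
subsequence converges strongly in $H^1_{loc}$ off finitely many rays $x=v_jt$.

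The limit is independent of $\tau$. It is weakly harmonic on $\H^2$ away from
finitely many points, which are removable, and so it is smooth \cite{He}. It
has finite energy on $S_t$. By \cite[Theorem 4.1]{ST2}, a self-similar wave
map of finite energy in $C$ is constant.

Hence a weak limit $T_\infty$ of $1_CT[\Pn]$ is supported on the rays and on
$\partial C$. It is divergence free because the flux tends to zero. Testing
with $(x^i-v_j^it)\varphi$ near a ray gives
$T_\infty^{i\beta}=v_j^iT_\infty^{0\beta}$. So
$T_\infty=\ell_{v_j}\otimes\ell_{v_j}\,T_\infty^{00}$ there. Testing with
$u\varphi$ near $\partial C$ shows that $e-\hat x\cdot p\to0$, that is,
$L\Pn$ and $\spartial\Pn$ tend to zero in $L^2$. So
$T_\infty=\ell_{\hat x}\otimes\ell_{\hat x}\,T_\infty^{00}$ there. In both
cases the divergence equation transports $T_\infty^{00}$ along rays, which
gives \eqref{Tlim}.

For smooth $\varphi$, the time derivative of the left side of \eqref{slice} is
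locally bounded, up to a term controlled by the flux. So \eqref{slice} follows
from \eqref{Tlim}. The continuous case follows by approximation.
\end{proof}

By \eqref{Tlim}, $\ell_v\,d\lambda(v)$ transforms as a vector under Lorentz
transformations. We call $\int\sqrt{1-|v|^2}\,d\lambda$ the \emph{mass} of the
limit.

\begin{lem}\label{mass}
Let $t_n\le t_n'$ be self-similar times whose limits have masses $\m$ and
$\m'$. Suppose that $(t_n'/t_n)^{1/2}\F_{[t_n,t_n']}\to0$. Then for every
$0<\sigma<1$, with $a=\sigma t_n$,
\[
 \m'+\limsup_{n\to\infty}\iint_{C_{[t_n,t_n']}}\frac{|X_a\Phi|^2}{\rho_a}
 \,dx\,dt\le\m+\sqrt\sigma E .
\]
In particular $\m'\le\m$.
\end{lem}

\begin{proof}
Put $f_\sigma(v)=(1+\sigma-|v|^2)\big((1+\sigma)^2-|v|^2\big)^{-1/2}$. Then
\[
 \sqrt{1-|v|^2}\le f_\sigma(v)\le\sqrt{1-|v|^2}+\sqrt\sigma .
\]
By \eqref{slice}, $M_a(t_n)\to\int f_\sigma\,d\lambda\le\m+\sqrt\sigma E$. The
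integrand of $M_a(t_n')$ is nonnegative. On a subsequence
$a/t_n'\to\sigma'\in[0,\sigma]$, and a neighborhood of the $j$-th ray then
contributes $E_j'f_{\sigma'}(v_j')$. So $\liminf M_a(t_n')\ge\m'$. Now apply
\eqref{mono}.
\end{proof}

\section{Persistence of Null Energy}

Let
\[
 \N(t,R)=\int_{t-R\le|x|\le t}e\,dx .
\]
The goal of this section is the following result.

\begin{prop}\label{persist}
Let $\Pn$ be a self-similar sequence in $C_{[a_n,T_n]}$ with limit measure
$\lambda$, and let $|\nu|$ be the total mass of $\nu$. For each $\delta>0$
there is $R<\infty$ such that, whenever $T_n'\to\infty$ and $T_n'=o(T_n)$,
\[
 \liminf_{n\to\infty}\N[\Pn](T_n',R)\ge|\nu|-\delta .
\]
\end{prop}

\subsection{Small outgoing waves}

For $\M=\S^2$, the next lemma is a form of \cite[Theorem 1.1]{DJKM2}. Like the
proof there, ours treats one renormalized frequency at a time. Implicit
constants in this section depend only on $\M$ unless stated otherwise.

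\begin{lem}\label{channel}
Let $\Psi^{(n)}$ be classical wave maps with energy at most
$\epsilon\le\epsilon(\eta)$. Suppose that at $t=1$
\[
 \|\nabla\Psi^{(n)}+\hat x\,\partial_t\Psi^{(n)}\|\to0,\qquad
 \int_{||x|-1|>\delta}e[\Psi^{(n)}]\,dx\to0\quad\text{for all }\delta>0 .
\]
Then
\[
 \limsup_{n\to\infty}\ \sup_{t\ge1}\int_{u\ge1/10}e[\Psi^{(n)}](t)\,dx
 \lesssim\eta^2\epsilon .
\]
\end{lem}

\begin{proof}
We drop the index $n$, and use repeatedly the commutator bound
\begin{equation}\label{comm}
 \|[P_k,f]\|_{L^2\to L^2}\lesssim2^{-k}\|\nabla f\|_{L^\infty} .
\end{equation}
Let $\delta=\eta^2$, and choose $k_0$ with $2^{-k_0}\approx\eta\delta$. Let
$\zeta$ be a cutoff supported in $||x|-1|\le\delta$ and equal to one on
$||x|-1|\le\delta/2$, with $|\nabla\zeta|\lesssim\delta^{-1}$. At $t=1$ set
\[
 b_k=\|(1-\zeta)\partial\Psi_k\|
 +\|\zeta(\nabla\Psi_k+\hat x\,\partial_t\Psi_k)\| .
\]
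The hypotheses give
\begin{equation}\label{init}
 \sum_{k\ge k_0}b_k^2\lesssim\eta^2\epsilon+o(1),\qquad
 \sum_{k<k_0}\|\partial\Psi_k(1)\|^2=o(1).
\end{equation}
The first bound follows from \eqref{comm}. The second follows from Bernstein's
inequality, since $\partial\Psi(1)$ is the sum of a term small in $L^2$ and a
term small in $L^1$.

Fix $t\ge1$. Take $U$ and $w$ from Theorem~\ref{small}, with $T>t$. Since
$\|\Psi_k\|\lesssim2^{-k}c_k$, we have
\begin{equation}\label{compare}
 \|U\partial\Psi_k-\partial w\|_{L^\infty L^2}\lesssim\eta c_k .
\end{equation}
In particular $\|\partial\Psi_k(t)\|\lesssim\|\partial\Psi_k(1)\|+\eta c_k$.
By \eqref{init}, the frequencies $k<k_0$ carry energy $O(\eta^2\epsilon)+o(1)$
at time $t$.

For $k\ge k_0$ let $z$ be the free wave with data
\[
 z(1)=\zeta U\Psi_k,\qquad
 \partial_tz(1)=\dv\big(\zeta U\nabla\Delta^{-1}\partial_t\Psi_k\big).
\]
It is supported in $|x|\le t+\delta$, and satisfies
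\[
 \|z\|_{L^\infty L^2}\lesssim2^{-k}c_k,\qquad
 \|\partial z(1)-\zeta U\partial\Psi_k(1)\|\lesssim\eta c_k .
\]
Hence $\|\partial(z-w)\|_{L^\infty L^2}\lesssim b_k+\eta c_k$. Consider
\[
 D(t)=\int\big((t+\delta)e[z]-x\cdot p[z]\big)\,dx .
\]
Since $\frac d{dt}\int x\cdot p[z]\,dx=\|\partial_tz\|^2$, the quantity
$D+\frac12\int z\cdot\partial_tz\,dx$ is conserved. The integrand of $D$ is
\[
 (u+\delta)\,e[z]+\tfrac12|x|\,|\nabla z+\hat x\,\partial_tz|^2,
\]
and both terms are nonnegative. So $D(1)\lesssim b_k^2+\eta^2c_k^2$, and
\[
 \|\partial z(t)\|_{L^2(u\ge1/20)}^2\lesssim D(t)\lesssim D(1)+2^{-k}c_k^2
 \lesssim b_k^2+\eta^2c_k^2 .
\]
By \eqref{compare}, the same bound holds for $\partial\Psi_k(t)$.

Finally, let $\chi(u)$ be a fixed Lipschitz function which vanishes for
$u\le1/20$ and equals one for $u\ge1/10$. By \eqref{comm},
$\chi\partial\Psi_k$ is localized at frequency $2^k$ up to an error
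$O(2^{-k}c_k)$. Therefore
\[
 \Big\|\chi\sum_{k\ge k_0}\partial\Psi_k(t)\Big\|^2
 \lesssim\sum_{k\ge k_0}\|\chi\partial\Psi_k(t)\|^2+2^{-2k_0}\epsilon
 \lesssim\eta^2\epsilon+o(1),
\]
uniformly in $t$.
\end{proof}

\subsection{One sector}

We first record how to cut off data. Let $f:\S^1\to\M$ be smooth, and suppose
that for some $q\in\R^N$ the number
\begin{equation}\label{fill}
 \kappa^2=\|f-q\|_{L^2(\S^1)}\|f-q\|_{H^1(\S^1)}
\end{equation}
is small. Then $\|f-q\|_{L^\infty}+\|f\|_{\dot H^{1/2}}\lesssim\kappa$.
Projecting the harmonic extension of $f$ onto $\M$, we fill the disc with
energy $O(\kappa^2)$. By inversion we can also fill its exterior, with a map
which is constant far away. If $f$ is the trace of smooth data given on the
other side of the circle, we smooth the junction and cut off the velocity in a
thin collar. This costs arbitrarily little energy.

Let $\A=\{\theta\in\S^1:\theta_1\ge-\frac{11}{16}\}$. This is the part of the
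unit circle outside the open disc $B_0=B(-\frac12e_1,\frac34)$.

\begin{lem}\label{sector}
Let $\Pn$ be a self-similar sequence whose limit measure has $v_j\in B_0$ for
all $j$, and $\nu(\A)<\epsilon(\eta)$. Then for large $n$, $\Pn$ agrees in
\[
 C\cap\{x_1\ge0,\ u\le\tfrac18,\ 1\le t\le T_n/2\}
\]
with a classical wave map $\Psi^{(n)}$ of energy at most $\epsilon(\eta)$. The
flux of $\Pn$ through $\{x_1\ge0,\ u=\frac1{10},\ 1\le t\le T_n/2\}$ is at most
$O(\eta^2\nu(\A))+o(1)$.
\end{lem}

\begin{proof}
We extend $\Pn$ outside $C$ as in \cite[Section 6.1]{ST2}. Choose
$t_0\in[T_n/2,T_n]$ with
$t_0\int_{|x|=t_0}|\spartial\Pn|^2ds\lesssim\F_{[a_n,T_n]}$. Fill the exterior
of $S_{t_0}$ using \eqref{fill}, and solve backward. The energy outside $C$
stays $O(\F_{[a_n,T_n]})+o(1)=o(1)$. So by the small data theory the extension
is smooth for $1\le t\le t_0$.

At $t=1$ the energy concentrates on a set of measure zero, so $\nabla\Pn\to0$
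in $L^1_{loc}$. By Poincar\'e's inequality there are constants $q_n$ with
$\Pn(1)-q_n\to0$ in $L^2$ of the annulus
$\frac34\le|x+\frac12e_1|\le\frac78$. Choose a circle $|x+\frac12e_1|=r_n$ in
this annulus on which $\Pn(1)-q_n$ tends to zero in $L^2$ and is bounded in
$H^1$. By \eqref{fill} we can replace the data inside this circle by data of
energy $o(1)$. Let $\Psi^{(n)}$ be the resulting solution.

By \eqref{slice}, its energy is at most $\nu(\A)+o(1)$, and it satisfies the
hypotheses of Lemma~\ref{channel}. Its flux through the whole cone
$u=\frac1{10}$, between time $1$ and any time $t$, is at most its energy in
$u\ge\frac1{10}$ at time $t$. Hence this flux is $O(\eta^2\nu(\A))+o(1)$.

By finite speed of propagation, $\Psi^{(n)}=\Pn$ where
$|x+\frac12e_1|\ge t-\frac18$ and $1\le t\le t_0$. This set contains the
required region, because $|x+\frac12e_1|\ge|x|$ when $x_1\ge0$.
\end{proof}

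If $\Pn$ is defined for all $t\ge1$ and is constant near $\partial C$, we can
extend it by that constant. Then $\Psi^{(n)}=\Pn$ in all of
$\{x_1\ge0,\ u\le\frac18,\ t\ge1\}$.

\subsection{Proof of Proposition~\ref{persist}}

Fix $\eta$. Let $\omega_1,\dots,\omega_I$ be equally spaced unit vectors, with
$I$ large, and put
\[
 \alpha=\pi/I,\qquad\beta=\cos2\alpha,\qquad\gamma=(1-\beta^2)^{-1/2}\approx
 \alpha^{-1}.
\]
The $i$-th frame has coordinates
\[
 t'=\gamma(t-\beta x\cdot\omega_i),\qquad
 x_1'=\gamma(x\cdot\omega_i-\beta t),\qquad x_2'=x\cdot\omega_i^\perp .
\]
Let $\nu_i$ be the null part of the limit measure in this frame. A direction
$\theta$ is sent to a direction $\theta'$, and its energy is multiplied by
\[
 \gamma(1-\beta\theta\cdot\omega_i)=\frac1{\gamma(1+\beta\theta_1')} .
\]
If $\theta'\in\A$, this factor is at most $4/\gamma$. That in turn forces
$|\theta-\omega_i|\lesssim\alpha$. These arcs have bounded overlap, so
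\begin{equation}\label{doppler}
 \sum_i\gamma\,\nu_i(\A)\lesssim|\nu| .
\end{equation}
As $I\to\infty$, the finitely many time-like velocities tend to $-e_1\in B_0$
in every frame. Thus we can fix $I$ so that Lemma~\ref{sector} applies in all
the frames.

The cone $\{t'-|x'|\ge\frac1{10}\}$ of the $i$-th frame has vertex
$(s,\beta s\omega_i)$, where $s=\gamma/10$. Let $\mathcal C$ be the union of
these cones. Then
\begin{equation}\label{union}
 \{u\ge2s\}\subset\mathcal C\subset\{u\ge(1-\beta)s\}.
\end{equation}
A point of $\partial\mathcal C$ lies on the cone whose vertex is nearest. So
the $i$-th face of $\partial\mathcal C$ lies in the sector
$x\cdot\omega_i\ge|x|\cos\alpha$. Also $|x|\ge t-2s$ on $\partial\mathcal C$.
Hence there is $t_1>s$, independent of $n$, such that $x_1'\ge0$ and $t'\ge1$
on the $i$-th face for $t\ge t_1$.

Since $T_n'=o(T_n)$, Lemma~\ref{sector} bounds the flux through the part
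$t_1\le t\le T_n'$ of this face, as measured in the $i$-th frame. By
\eqref{pos}, the flux in the original frame is at most $2\gamma$ times larger.
By \eqref{doppler}, the total flux through $\partial\mathcal C$ between $t_1$
and $T_n'$ is therefore $O(\eta^2|\nu|)+o(1)$.

At time $t_1$, the energy in $C\setminus\mathcal C$ is at least $|\nu|-o(1)$,
by \eqref{slice} and \eqref{union}. Energy can leave this region only through
$\partial\mathcal C$. Using \eqref{union} again, we obtain
\[
 \N[\Pn](T_n',2s)\ge|\nu|-O(\eta^2|\nu|)-o(1).
\]
It remains to take $\eta$ small and $R=2s$. \qed

\section{A Compactness Result for Homogeneous Targets}

In this section $\M$ is homogeneous. Fix Killing fields $K_a$ which span every
tangent space, and let $Y_a=(\sum_bK_b\otimes K_b)^{-1}K_a$. To a map $\phi$
we associate the one-forms $J^a[\phi]=K_a(\phi)\cdot d\phi$. Then
\begin{equation}\label{frame}
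 d\phi=\sum_aY_a(\phi)J^a[\phi].
\end{equation}
Wave maps satisfy $\partial^\alpha J^a_\alpha=0$.

Suppose that $\omega:\R^2\to\M$ has finite energy and $\dv J^a[\omega]=0$ for
all $a$. Testing with $Y_a(\omega)\cdot\psi$ and summing over $a$ shows that
$\omega$ is weakly harmonic. Hence it is smooth \cite{He} and extends smoothly
to $\S^2$ \cite{SU}. In particular $\nabla^2\omega\in L^1$. If $\omega$ is not
constant, its energy is bounded below by a positive constant depending only on
$\M$ \cite{SU}.

\begin{prop}\label{bubble}
Let $\Pn$ be a self-similar sequence with limit measure $\lambda$, and let
$\eta>0$. For large $n$ there are sets $\T_n\subset[1,2]$ with
$|\T_n|\ge1-\eta$ and the following property. If $\tau_n\in\T_n$, then on a
subsequence $\partial\Pn(\tau_n)$ has a decomposition
\eqref{res}--\eqref{orth} in $L^2(|x|\le(1-\sigma)\tau_n)$, for all small
$\sigma>0$. The velocities are the $v_j$, and the rest masses of the solitons
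with velocity $v_j$ add up to $E_j\sqrt{1-|v_j|^2}$.
\end{prop}

We need two lemmas. The first is a version of the Hodge decomposition in
\cite{LR,Gr}.

\begin{lem}\label{hodge}
Let $\Omega'\Subset\Omega$ be bounded open sets in $\R^2$ or $\R^3$. Let
$\phi_n:\Omega\to\M$ be smooth and bounded in $H^1$. Suppose that
$\dv J^a[\phi_n]=\dv F^a_n$ for all $a$, where $F^a_n\to0$ in $L^2$. Then on
$\Omega'$
\[
 \nabla\phi_n=G_n+o_{L^2}(1),\qquad G_n\text{ bounded in }W^{1,1}.
\]
\end{lem}

\begin{proof}
Drop the indices $a$ and $n$. Let $\chi\in C_c^\infty(\Omega)$ equal one near
$\overline{\Omega'}$, and set
\[
 W_{\alpha\beta}=\partial_\alpha(\chi K(\phi))\cdot\partial_\beta(\chi\phi)
 -\partial_\beta(\chi K(\phi))\cdot\partial_\alpha(\chi\phi).
\]
These sums of Jacobians are bounded in the Hardy space $\mathcal H^1$
\cite{CLMS}. They equal $\partial_\alpha J_\beta-\partial_\beta J_\alpha$ where
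$\chi=1$. Put
\[
 B_\beta=\sum_\alpha\Delta^{-1}\partial_\alpha W_{\alpha\beta},\qquad
 Z=\nabla\Delta^{-1}\dv(\chi F).
\]
Then $B$ is bounded in $W^{1,1}_{loc}$, since Riesz transforms preserve
$\mathcal H^1$, and $Z\to0$ in $L^2$. Near $\overline{\Omega'}$ the form
$J-Z-B$ is harmonic and bounded in $L^1$. So it is bounded in $C^1(\Omega')$.
Thus $J-Z$ is bounded in $W^{1,1}\cap L^2(\Omega')$. By \eqref{frame} we may
take $G=\sum_aY_a(\phi)(J^a-Z^a)$.
\end{proof}

\begin{lem}\label{profile}
Let $\phi_n$ be smooth maps of bounded energy from a disc $B\subset\R^2$
centered at $0$ to $\M$. Assume that:
\begin{enumerate}[(i)]
\item $\nabla\phi_n\to0$ in $L^2$ outside every neighborhood of $0$;
\item $\nabla\phi_n=G_n+o_{L^2}(1)$, with $G_n$ bounded in $W^{1,1}(B)$;
\item if $y_n\to0$ and $r_n\to0$, then every subsequential $L^2_{loc}$ limit
$\omega$ of $\phi_n(y_n+r_n\,\cdot)$ satisfies $\dv J^a[\omega]=0$ for all $a$.
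\end{enumerate}
Then on a subsequence
\[
 \nabla\phi_n=\sum_l\nabla\omega_{l,n}+o_{L^2(B)}(1),\qquad
 \omega_{l,n}=\omega_l\Big(\frac{\cdot-y_{l,n}}{r_{l,n}}\Big).
\]
The sum is finite, the $\omega_l$ are nonconstant harmonic maps, and the
parameters tend to zero and obey \eqref{orth}. Moreover
$\phi_n(y_{l,n}+r_{l,n}\,\cdot)\to\omega_l$ almost everywhere.
\end{lem}

\begin{proof}
We extract profiles as in \cite{Ge}, using the norm
$\|f\|_*=\sup_{r>0}r\|\exp(r^2\Delta)f\|_{L^\infty}\lesssim\|f\|$. Let
$\chi\in C_c^\infty(B)$ equal one near $0$. Suppose that some profiles have
been found, and that
\[
 f_n=\chi\nabla\phi_n-\sum_l\nabla\omega_{l,n}
\]
tends weakly to zero under each of their rescalings.

If $\|f_n\|_*\not\to0$, there are $y_n,r_n$ such that $r_nf_n(y_n+r_n\,\cdot)$
has a nonzero weak limit on a subsequence. The new parameters must be
orthogonal to the old ones in the sense of \eqref{orth}. So this limit is also
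the weak limit of the rescaled $\chi\nabla\phi_n$. By (i), $y_n\to0$ and
$r_n\to0$. By (iii), the limit is $\nabla\omega$ for a nonconstant harmonic
map $\omega$. Subtracting this profile lowers $\lim\|f_n\|^2$ by
$\|\nabla\omega\|^2$, which is bounded below. So after finitely many steps
$\|f_n\|_*\to0$.

By (ii), $f_n$ differs by $o_{L^2}(1)$ from
$g_n=\chi G_n-\sum_l\nabla\omega_{l,n}$, and $\nabla g_n$ is bounded in $L^1$.
The refined Sobolev inequality in $\R^2$,
\[
 \|g\|^2\lesssim\|\nabla g\|_{L^1}\|g\|_*
\]
(see \cite{Le}), now gives $\|g_n\|\to0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{bubble}]
By \eqref{slice}, it suffices to treat each of the finitely many rays. Let $v$
be the velocity of one of them, and let $X=\partial_t+v\cdot\nabla$. Let
$\Omega$ be a thin tube around this ray for $\frac12<t<3$. We have
$X=(\rho_0/t)X_0+(v-x/t)\cdot\nabla$, and the energy concentrates on the ray.
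So $X\Pn\to0$ in $L^2(\Omega)$.

The form $g_+^{\alpha\beta}=g^{\alpha\beta}+2(1-|v|^2)^{-1}X^\alpha X^\beta$ is
positive definite, and the conservation laws read
\[
 g_+^{\alpha\beta}\partial_\alpha J^a_\beta
 =2(1-|v|^2)^{-1}X\big(J^a(X)\big),\qquad J^a(X)\to0\text{ in }L^2(\Omega).
\]
After a linear change of variables, Lemma~\ref{hodge} applies. In a smaller
tube we get $\partial\Pn=G_n+o_{L^2}(1)$, with $G_n$ bounded in $W^{1,1}$.

Let $k_n(t)$ be the integral of $|X\Pn|^2$ over the $t$-section of $\Omega$.
Then $k_n\to0$ in $L^1$. By Chebyshev's inequality and the Hardy--Littlewood
maximal theorem, we can remove from $[1,2]$ a set of any prescribed positive
measure so that, uniformly in the remaining times $\tau$,
\begin{equation}\label{times}
 \|G_n(\tau)\|_{W^{1,1}_x}\lesssim_\eta1,\quad
 \|(\partial\Pn-G_n)(\tau)\|_{L^2_x}\to0,\quad
 \sup_{r>0}\frac1r\int_{\tau-r}^{\tau+r}k_n\,dt\to0 .
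\end{equation}

For such times $\tau_n$ let $\phi_n(y)=\Pn(\tau_n,v\tau_n+A_v^{-1}y)$.
Conditions (i) and (ii) of Lemma~\ref{profile} hold by \eqref{slice} and
\eqref{times}. To check (iii), let $x_n-v\tau_n\to0$ and $r_n\to0$, and
consider the wave maps $\Pn(\tau_n+r_nt,x_n+r_nx)$. By the energy bound, a
subsequence converges in $C_tL^2_{loc}$, and weakly in $H^1_{loc}$, to a map
$Q$. The last part of \eqref{times} gives $XQ=0$, so
$Q=\omega(A_v(x-vt))$. The conservation laws pass to the limit, where they
become $\dv J^a[\omega]=0$.

Lemma~\ref{profile} now gives the decomposition of $\nabla\Pn(\tau_n)$. That of
$\partial_t\Pn(\tau_n)$ follows because $k_n(\tau_n)\to0$. By \eqref{orth} and
\eqref{slice}, the energies of the solitons add up to the energy $E_j$ of the
ray. This is the claim about rest masses.
\end{proof}

\section{Proof of the Main Results}

\subsection{Elimination of null energy}

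The energy $\E_{S_t}-\N(t,R)$ inside the cone $\{u\ge R\}$ is nondecreasing in
$t$. So when $t_*=\infty$ the limit $\N(\infty,R)$ exists, and we define
\[
 E_{rad}=\lim_{R\to\infty}\N(\infty,R).
\]
When $t_*=0$ we put $E_{rad}=0$. We claim that every limit measure at
self-similar times $t_n$ satisfies
\begin{equation}\label{nu}
 |\nu|\le E_{rad}.
\end{equation}

Let $t_*=0$. For each fixed $s$ we have $\N(s,\sqrt{t_n})\to0$. So there are
$s_n\to0$ with $s_n/t_n\to\infty$ and $\N(s_n,\sqrt{t_n})\to0$.
Proposition~\ref{persist}, with $T_n=\sqrt{s_n}/t_n$ and $T_n'=s_n/t_n$, gives
$\nu=0$.

Let $t_*=\infty$. Choose $T_n'\ge n$ so large that
$\N(T_n't_n,nt_n)\le E_{rad}+\frac1n$. Proposition~\ref{persist}, with
$T_n=nT_n'$, gives \eqref{nu}.

We now pass to arbitrary times. Suppose that
$\N(s_n,\sigma_ns_n)\ge E_{rad}+c$ for some $s_n\to t_*$, $\sigma_n\to0$ and
$c>0$. By Lemma~\ref{window} there are self-similar times $t_n\le s_n$ with
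$\sigma_ns_n=o(t_n)$. By the monotonicity noted above,
\[
 \N(t_n,\sigma_ns_n)\ge\N(s_n,\sigma_ns_n)-\F_{[t_n,s_n]}
 \ge E_{rad}+c-o(1).
\]
By \eqref{slice}, this contradicts \eqref{nu}. Hence
\begin{equation}\label{nonull}
 \lim_{\sigma\to0}\ \limsup_{t\to t_*}\N(t,\sigma t)\le E_{rad}.
\end{equation}
This proves part A) of Theorem~\ref{blow}. Subtracting $\N(t,R)$ gives part A)
of Theorem~\ref{glob}.

\subsection{Convergence of the mass}

Let $\M$ be homogeneous, and hence real analytic. By the
{\L}ojasiewicz--Simon inequality \cite{Si}, the energy is locally constant on
the set of harmonic maps $\S^2\to\M$ with the $C^\infty$ topology. This space
is second countable. So the set $\Sigma$ of finite sums of energies of such
maps is countable. By Proposition~\ref{bubble}, the mass of every limit measure
lies in $\Sigma$.

Divide a neighborhood of $t_*$ into consecutive intervals $I_k$. We let their
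endpoint ratios tend to infinity so slowly that $(b/a)^{1/2}\F_{[a,b]}\to0$
when $[a,b]$ is a union of five consecutive intervals. By Lemma~\ref{window}
there are self-similar times $t_k\in I_k$. Put
\[
 \m_k=\int_{S_{t_k}}\sqrt{1-|x|^2/t_k^2}\;e\,dx .
\]
By \eqref{slice}, all limit points of $\m_k$ lie in $\Sigma$. By
Lemma~\ref{mass},
\[
 \limsup(\m_{k+1}-\m_k)\le0\ \text{ if }t_*=\infty,\qquad
 \liminf(\m_{k+1}-\m_k)\ge0\ \text{ if }t_*=0 .
\]
In either case the limit points of $\m_k$ form an interval. Since $\Sigma$ is
countable, $\m_k$ converges to some $\m_*$.

Now let $s_n\to t_*$ be arbitrary, with $s_n\in I_{k(n)}$. Apply
Lemma~\ref{mass}, along subsequences, between the times $t_{k(n)\pm2}$. Both
masses equal $\m_*$. After rescaling by $s_n$ these two times tend to $0$ and
$\infty$, and $X_a$ tends to $X_0$. So for every compact set $K$ in the open
cone, the maps $\Pn=\Phi(s_n\,\cdot)$ obey
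\[
 \limsup_{n\to\infty}\iint_K\rho_0^{-1}|X_0\Pn|^2\,dx\,dt\le\sqrt\sigma E
 \qquad\text{for all }0<\sigma<1 .
\]
Thus \emph{every sequence of times tending to $t_*$ is self-similar}. Two more
applications of Lemma~\ref{mass} show that all its limits have mass $\m_*$.

Proposition~\ref{bubble} therefore applies to a subsequence of any $s_n$. The
annulus which it omits has small energy within $S_t$, respectively $D_t$, by
part A). This proves part B) of Theorem~\ref{blow} and its analogue at
infinity.

\subsection{All times for maps into $\S^2$}

Let $s_n\to t_*$ be arbitrary and $\Pn=\Phi(s_n\,\cdot)$. Pass to a subsequence
which has a limit measure, and which resolves at times $\tau_n\in[1,2]$ as in
Proposition~\ref{bubble}. After reflecting the target if necessary, the
hypothesis gives
\[
 \limsup\int_{S_{\tau_n}}(e-\q)\,dx<8\pi
\]
on a further subsequence. A harmonic map $\omega:\S^2\to\S^2$ has energy
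$4\pi|\deg\omega|$. By \eqref{orth} and dominated convergence, each soliton
$Q_l$ contributes $\E[Q_l]-4\pi\deg\omega_l\ge0$ to this integral. A soliton of
negative degree would contribute at least $8\pi$. So all degrees are positive.

Consider one ray, and rotate so that its velocity is $v=|v|e_1$. Let
$\kappa=\sqrt{1-|v|^2}$ and $X=\partial_t+v\cdot\nabla$. Bogomolny's identity
takes the form
\begin{equation}\label{bog}
 T(\partial_t,X)-\kappa\q=\tfrac12|X\Phi|^2
 +\tfrac12|\partial_2\Phi-\kappa\,\Phi\times\partial_1\Phi|^2 .
\end{equation}
Let $\mathcal B_n(t)$ be the integral of \eqref{bog} for $\Pn$ against
$\chi(x-vt)$, where $\chi$ is a cutoff to a small neighborhood of $0$. By
\eqref{slice}, the first term on the left contributes $\kappa^2E_j+o(1)$. At
time $\tau_n$ the integral of $\q$ tends to the rest mass $\kappa E_j$ of the
ray. So $\mathcal B_n(\tau_n)\to0$.

Both terms on the left of \eqref{bog} are densities of conserved currents of
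size $O(e)$. The energy tends to zero on the support of $\nabla\chi(x-vt)$.
Hence $\mathcal B_n(1)\to0$ as well.

Thus $X\Pn(1)\to0$ in $L^2$ near $v$, and $\phi_n(y)=\Pn(1,v+A_v^{-1}y)$
satisfies
\[
 \phi_n\times\partial_1\phi_n=\partial_2\phi_n+o_{L^2}(1),\qquad
 \phi_n\times\partial_2\phi_n=-\partial_1\phi_n+o_{L^2}(1).
\]
The left sides are the components of the forms $J^a[\phi_n]$ for the rotations
of $\S^2$. So $\dv J^a[\phi_n]=\dv F^a_n$ with $F_n^a\to0$ in $L^2$. This
property survives rescaling, which gives condition (iii) of
Lemma~\ref{profile}. Lemma~\ref{hodge} in dimension two gives condition (ii),
and \eqref{slice} gives (i). Together with part A), we obtain the resolution at
the times $s_n$ themselves. This proves part C) of Theorem~\ref{blow} and
completes part B) of Theorem~\ref{glob}.

\subsection{The radiation}

We prove part C) of Theorem~\ref{glob}. Fix $R$, and let $\chi$ be smooth and
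nonincreasing, with $\chi=1$ on $(-\infty,R]$ and $\chi=0$ on $[R+1,\infty)$.
Let $V=\chi(u)\partial\Phi$. We first find a free wave $w_R$ with
\begin{equation}\label{wR}
 \|V(t)-\partial w_R(t)\|\to0 .
\end{equation}
Below, $t$ is large and constants may depend on $\Phi$ and $R$.

\step{1}{Decay of the nonlinearity} Let
\[
 g(t)=\int_{u\le R+1}\big(|L\Phi|^2+|\spartial\Phi|^2\big)\,dx .
\]
Then $g\in L^1$, since the flux through each cone $u=const$ is at most $E$.
There is no flux through $\partial C$, so \eqref{mono} holds with $a=0$ and
without its last term. In $c\le u\le R+1$ we have $\rho_0\approx t^{1/2}$, and
therefore $g(t)\lesssim t^{-1/2}M_0(t)\lesssim t^{-1/2}$.

From $2\rho_0X_0=(t+|x|)L+u\bL$ we get in the same region
\[
 t^{1/2}|L\Phi|^2\lesssim\rho_0^{-1}|X_0\Phi|^2+t^{-3/2}e .
\]
The right side is integrable in space-time. Since
$|\Box\Phi|\lesssim|L\Phi||\bL\Phi|+|\spartial\Phi|^2$, it follows that
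\begin{equation}\label{N}
 \int^\infty t^{1/2}\|\Box\Phi(t)\|_{L^1(u\le R+1)}^2\,dt<\infty .
\end{equation}

\step{2}{Bounded frequencies} Let $\Pi_k$ be the projection to
$2^{-k}\le|\xi|\le2^k$, and let $z=\Pi_kz$ be a free wave of unit energy. Then
\begin{equation}\label{disp}
 \int_0^\infty t^{-1/2}\|\partial z(t)\|_{L^\infty}^2\,dt\lesssim_k1 .
\end{equation}
This follows by the $TT^*$ argument from the dispersive bound $|t-s|^{-1/2}$.
Indeed, the kernel $t^{-1/4}|t-s|^{-1/2}s^{-1/4}$ is bounded on
$L^2(0,\infty)$ by Schur's test with the weight $s^{-1/2}$.

The polarized energy identity reads
\[
 \frac d{dt}\int V\cdot\partial z\,dx
 =\int\chi'(u)\big(L\Phi\cdot Lz+\spartial\Phi\cdot\spartial z\big)\,dx
 -\int\chi\,\Box\Phi\cdot\partial_tz\,dx .
\]
Use $g\in L^1$ and the flux bound for $z$ in the first term, and
\eqref{N}--\eqref{disp} in the second. We find that $\int V\cdot\partial z\,dx$
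converges as $t\to\infty$, uniformly in $z$.

Let $z_t$ be the free wave for which $\partial z_t(t)$ is the orthogonal
projection of $V(t)$ onto the gradients of free waves. We have shown that
$z_t$ converges weakly to a free wave $w_R$, and that $\Pi_kz_t$ converges
strongly for each $k$. The spatial curl of $V$ has norm $O(g^{1/2})\to0$.
Consequently
\begin{equation}\label{mid}
 \|\Pi_k(V-\partial w_R)(t)\|\to0\qquad\text{for each }k .
\end{equation}

\step{3}{Low and high frequencies} Since $V$ is supported in an annulus of
bounded width, Schur's test gives $\|P_{\le-k}V\|\lesssim2^{-k/2}$.

For high frequencies, take self-similar times $t_n$ and the frames from the
proof of Proposition~\ref{persist}. Apply Lemma~\ref{sector} and the remark
after it, for one large $n$. We obtain finitely many classical wave maps
$\Psi_i$, each of small energy in its own frame. For large $t$, every point
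with $0\le u\le R+1$ has a unit neighborhood in which $\Phi$ equals one of
them.

In its own frame, $\partial\Psi_i$ is continuous under space-time translations
in the $L^\infty L^2$ norm. Indeed, $\sum c_k^2<\infty$ in Theorem~\ref{small},
and $\partial^2P_k\Psi_i\in L^\infty L^2$ for each $k$ by the equation and
Bernstein's inequality. The slab $C_{[T,2T]}$ lies in a slab of length $O(T)$
in each frame. Hence
\[
 \lim_{h\to0}\ \limsup_{T\to\infty}\frac1T\int_T^{2T}
 \|V(t,\cdot+h)-V(t)\|^2\,dt=0 ,
\]
and so
$\lim_{k\to\infty}\limsup_{T\to\infty}T^{-1}\int_T^{2T}\|P_{>k}V\|^2dt=0$.
With \eqref{mid}, this gives
\[
 \frac1T\int_T^{2T}\|V-\partial w_R\|^2\,dt\to0 .
\]
But $\|V(t)\|$ is monotone and $z_t\rightharpoonup w_R$. So
$\|V(t)-\partial w_R(t)\|$ has a limit, and \eqref{wR} follows.

\step{4}{Removing the cutoff} For $R'>R$, \eqref{wR} gives
\[
 \|\partial(w_R-w_{R'})\|^2\le2\big(E_{rad}-\N(\infty,R)\big).
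\]
So $w_R$ converges to a free wave $w$ as $R\to\infty$. By \eqref{nonull}, the
same bound holds for
$\limsup_{t\to\infty}\|1_{\R^2\setminus D_t}\partial\Phi-V\|^2$. Letting
$R\to\infty$ finishes the proof. \qed

\subsection{Proof of Corollary~\ref{cor}}

If $T_+=\infty$, translate time so that $\Phi$ is constant in $\{u\le1\}$, and
apply Theorem~\ref{glob}.

Let $T_+<\infty$. By the small data theory, $\Phi$ extends smoothly to time
$T_+$ away from finitely many points. Put $V=\partial\Phi(T_+)$ away from these
points. Then $V\in L^2$ by Fatou's lemma. Move one singular point to the origin
and reverse time. For small $t<t_0$ and $R>0$, the energy identity gives
\[
 \int_{t\le|x|\le t+R}e(t)\,dx\le\int_{t_0\le|x|\le t_0+R}e(t_0)\,dx
 +\F_{[t,t_0]} .
\]
The right side is small uniformly in $t$ if we take first $t_0$ and then $R$
small. So $\partial\Phi(t)-V\to0$ in $L^2$ outside the singular cones. Inside
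them $V$ is negligible, and Theorem~\ref{blow} applies. If $\eta$ is small, the
sets $\T_n$ of the finitely many singular points intersect. This gives a common
sequence of times.

Finally let $\M=\S^2$ and, say, $\deg\Phi\ge0$. Since $e-\q\ge0$,
\[
 \E_{S_t}-\Big|\int_{S_t}\q\,dx\Big|\le\int_{\R^2}(e-\q)\,dx
 =\E[\Phi]-4\pi\deg\Phi<8\pi .
\]
So the hypothesis for resolution at all times holds in every cone. \qed

\end{document}
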